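\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\numberwithin{equation}{section}

\title{Convex Means and Optimality of the Triangular Lattice\\ among Bravais Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare planar Bravais lattices of the same area through the distribution of the values of the periodic functions that they generate. We first prove that the triangular lattice minimizes every convex mean of the density of a lattice state in the lowest Landau level. It is the only minimizer of each $L^r$ norm, $1<r\leq\infty$, and the only maximizer of the entropy. This confirms a prediction made by Nonnenmacher and Voros in 1998. We then prove the same inequality for convex means for the heat kernel of a flat torus at any time, for its Green function, and for the periodization of any integrable completely monotonic potential. Montgomery's theorem on minimal theta functions and the polarization theorem of B\'etermin, Faulhuber and Steinerberger are the two endpoint cases for the heat kernel, and we obtain a proof of both which needs no numerical estimate.
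\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}

A periodic array of identical sources in the plane creates a periodic field. When the number of sources per unit area is given, the average of this field is fixed, and one may ask which array makes it as uniform as possible. Let $L\subset\R^2$ be a Bravais lattice of area $1$, let $T_L=\R^2/L$, and let $\Lambda$ be the triangular lattice of area $1$. The question arises for the following fields.
\begin{itemize}
\item The density $H_L$ of the \emph{lattice state} with simple zeros on $L$. It is the $L$-periodic function of mean $1$ such that
\begin{equation}\label{defH}
\Delta\log H_L=4\pi\Big(\sum_{w\in L}\delta_w-1\Big).
\end{equation}
It describes Abrikosov's vortex lattices in superconductors \cite{Abr} and in rapidly rotating condensates \cite{ABN}. It is also the Husimi density of a quantum state on a torus \cite{NV}.
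\item The temperature created by heat sources on $L$, that is to say the heat kernel
$$
p_L(z,s)=\frac1{2\pi s}\sum_{w\in L}e^{-\|z-w\|^2/2s},\qquad s>0.
$$
\item The potential $\sum_{w\in L}f(\|z-w\|^2)$ created by a crystal, with a neutralizing background if the interaction has long range, as in the Coulomb case.
\end{itemize}

For a few measures of uniformity the answer is known. Montgomery \cite{Mont} proved that $\Lambda$ minimizes $\max p_L(\cdot,s)=p_L(0,s)$ for every $s$. By Parseval's formula, his theorem also settles the $L^2$ norms of $p_L$ and of $H_L$ (see \cite{NV,ABN}). Bernstein's theorem extends it to completely monotonic pair energies, see \cite{CK} and \cite[Proposition 3.1]{Bet}. Baernstein \cite{Baer} studied extremal problems for the heat kernels of flat tori and located the minimum of $p_\Lambda(\cdot,s)$; for the heat kernel, the question treated here belongs to his circle of problems. B\'etermin, Faulhuber and Steinerberger \cite{BFS} showed, through a long series of estimates, that $\Lambda$ maximizes $\min p_L(\cdot,s)$. Let us also mention the study of the critical points of $p_L$ in \cite{CLZ}, the results of \cite{OMC} on kernels which depend only on the geodesic distance in $T_L$, and the recent proof \cite{OAI} of the optimality of $\Lambda$ among all configurations for pair energies.

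Nonnenmacher and Voros \cite{NV} measured the uniformity of a Husimi density by several invariants, among which its $L^r$ norms, its supremum, its entropy and its geometric mean. In \cite[Section 3.3.1]{NV} they predicted that the triangular lattice gives the best equidistributed lattice state. They proved this for two invariants, the geometric mean and the $L^2$ norm. These two reduce to classical functions of the lattice, the Dedekind function and the theta function. To our knowledge the prediction has remained open for the others. Our first theorem proves it for all of them at once.

\begin{thm}\label{THM1}
Let $L$ be a Bravais lattice of area $1$ which is not a rotation of $\Lambda$.

\medskip\noindent\textnormal{\textbf{A. Convex means.}} For any convex function $\varphi$ on $(0,+\infty)$,
$$
\int_{T_\Lambda}\varphi(H_\Lambda)\leq\int_{T_L}\varphi(H_L).
$$
The inequality is strict if $\varphi$ is strictly convex and the left-hand side is finite.

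\medskip\noindent\textnormal{\textbf{B. Supremum.}} We have $\max H_\Lambda<\max H_L$.
\end{thm}

In order to treat the two other fields together, we call \emph{admissible} a nonzero positive Borel measure $\mu$ on $(0,+\infty)$ such that $\int e^{-\varepsilon s}d\mu(s)<+\infty$ for all $\varepsilon>0$, and we set
\begin{equation}\label{defU}
U_L^\mu(z):=\int_0^{+\infty}\big(p_L(z,s)-1\big)\,d\mu(s).
\end{equation}
Up to an additive constant, this covers the heat kernel, the Green function of $T_L$, the periodic Riesz potentials of exponent in $(0,2)$, and all the sums $\sum_{w\in L} f(\|z-w\|^2)$ with $f$ completely monotonic and integrable (see Section \ref{secadm}).

\begin{thm}\label{THM2}
Let $\mu$ be admissible and let $L$ be a Bravais lattice of area $1$ which is not a rotation of $\Lambda$. Let $\varphi$ be convex on an open interval in which $U_L^\mu$ and $U_\Lambda^\mu$ lie almost everywhere. Then
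$$
\int_{T_\Lambda}\varphi(U_\Lambda^\mu)\leq\int_{T_L}\varphi(U_L^\mu).
$$
The inequality is strict if $\varphi$ is strictly convex and the left-hand side is finite.
\end{thm}

For instance, at every time, the triangular torus is the only one on which the heat kernel has the largest entropy, the smallest $L^r$ norm for a given $r>1$, or the smallest $L^r$ distance to equilibrium. By scaling, both theorems hold for any fixed area. They are statements among Bravais lattices, and we claim nothing about more general configurations.

As in \cite{Mont}, we deform $L$ by sliding its rows. We show that this deformation decreases the convex means on \emph{each} circle of the torus parallel to the rows. The reason is an integral representation: between two rows, the heat kernel is the sum of two symmetric unimodal functions, one attached to each row. The sign of the derivative is then given by reflections, as in the two-point symmetrization of Baernstein and Taylor \cite{BT}.

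The paper is organized as follows. Section 2 contains the notation and two reductions. In Section 3 we establish the integral representation and treat the heat kernel. Theorem \ref{THM1} is proved in Section 4 and Theorem \ref{THM2} in Section 5. Each proof is followed by examples.

\section{Preliminaries}

\subsection{Bravais lattices, theta functions and heat kernels}

We identify $\R^2$ with $\C$. For $\tau=x+iy$ with $y>0$, let $L_\tau=y^{-1/2}(\Z+\tau\Z)$. The parameters $\tau$, $\tau+1$, $-\bar\tau$ and $1/\bar\tau$ give isometric lattices. Any lattice of area $1$ is isometric to some $L_\tau$ with $0\leq x\leq1/2$ and $y\geq\sqrt3/2$, and $\Lambda$ corresponds to $x=1/2$, $y=\sqrt3/2$.

For $t>0$ and $q=e^{-2\pi^2t}$, we write
$$
\gamma_t(u)=\frac{e^{-u^2/2t}}{\sqrt{2\pi t}},\qquad
\theta_t(u)=\sum_{m\in\Z}\gamma_t(u-m)=1+2\sum_{m\geq1}q^{m^2}\cos2\pi mu .
$$
Jacobi's triple product formula reads
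\begin{equation}\label{triple}
\theta_t(u)=\Theta_t(\cos2\pi u),\qquad
\Theta_t(c)=\prod_{n\geq1}(1-q^{2n})(1+2q^{2n-1}c+q^{4n-2}).
\end{equation}
Each factor is affine, positive and increasing on $[-1,1]$. Hence
\begin{equation}\label{Thetapos}
\Theta_t>0,\quad\Theta_t'>0,\quad\Theta_t''>0\qquad\text{on }[-1,1].
\end{equation}
This use of the product formula goes back to \cite{Mont}.

On $T_{L_\tau}$ we use the coordinates $z=y^{-1/2}(u+iyv)$. The area element is $du\,dv$, the square $[0,1]^2$ is a fundamental domain, and the lattice points are $(u,v)=(m+kx,k)$ with $m,k\in\Z$. For $t,\sigma>0$, let
\begin{equation}\label{defK}
K(u,v)=K_{t,\sigma}(u,v):=\sum_{k\in\Z}\gamma_\sigma(v-k)\,\theta_t(u-kx).
\end{equation}
Then
\begin{equation}\label{pK}
p_{L_\tau}(z,s)=K_{t,\sigma}(u,v)\qquad\text{for }t=sy,\quad\sigma=s/y .
\end{equation}
Since $(k-v)\gamma_\sigma(v-k)=\sigma\partial_v\gamma_\sigma(v-k)$, we have
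\begin{equation}\label{dxK}
\partial_xK=-v\,\partial_uK-\sigma\,\partial_u\partial_vK .
\end{equation}
All our fields are even and $L_\tau$-periodic, hence invariant under $(u,v)\mapsto(x-u,1-v)$. For such a function $F$,
\begin{equation}\label{half}
\int_{T_{L_\tau}}F=2\int_0^{1/2}\int_0^1F(u,v)\,du\,dv .
\end{equation}

\subsection{Admissible measures and completely monotonic potentials}\label{secadm}

As $s\to+\infty$, the function $p_{L_\tau}-1$ and its derivatives in $(u,v,x)$ decay exponentially. As $s\to0$, they remain bounded away from the lattice points. Both facts hold locally uniformly in $\tau$. Thus, for $\mu$ admissible, \eqref{defU} is smooth outside the lattice and can be differentiated under the integral sign. Moreover $\|p_L(\cdot,s)-1\|_{L^1}\leq2$, and $\mu$ is finite on bounded sets. By dominated convergence, $\tau\mapsto U_{L_\tau}^\mu$ is therefore continuous with values in $L^1([0,1]^2)$, and $U^\mu_{L_\tau}$ has mean zero.

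\begin{examples}\label{exmu}
\begin{itemize}
\item A Dirac mass at $s$ gives $p_L(\cdot,s)-1$.
\item Let $f\neq0$ be completely monotonic and integrable on $(0,+\infty)$. By Bernstein's theorem, used as in \cite{CK,Bet}, we have $f(r)=\int(2\pi s)^{-1}e^{-r/2s}d\mu(s)$ for a positive measure $\mu$ of finite mass $\pi\int_0^{+\infty}f$. Then
$$
U_L^\mu(z)=\sum_{w\in L}f(\|z-w\|^2)-\pi\int_0^{+\infty}f .
$$
This includes the interactions $e^{-a\|z\|}$, $e^{-a\|z\|}/\|z\|$ and the Bessel function $K_0(a\|z\|)$.
\item The measure $s^{-\alpha/2}ds$, with $0<\alpha<2$, gives a multiple of the Riesz potential $\|z\|^{-\alpha}$, periodized with a neutralizing background.
\item The measure $ds/2$ gives the Green function $G_L$, which solves $-\Delta G_L=\sum_{w\in L}\delta_w-1$. Comparing with \eqref{defH}, we get, for a constant $c_L>0$,
\begin{equation}\label{HG}
H_L=c_L\,e^{-4\pi G_L}.
\end{equation}
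\end{itemize}
\end{examples}

\subsection{Bell functions}

\begin{defi}
A \textbf{bell} is a smooth, even, $1$-periodic function $B$ such that $B'\leq0$ on $(0,1/2)$. It is \textbf{strict} if $B'<0$ on $(0,1/2)$. We say that $u\mapsto B(u-c)$ is a bell \textbf{centred at} $c$.
\end{defi}

By \eqref{triple} and \eqref{Thetapos}, $\theta_t$ is a positive strict bell. The opposite of a bell centred at $c$ is a bell centred at $c+1/2$. A bell is a nondecreasing function of $\cos2\pi u$, and
$\cos2\pi(c-r)-\cos2\pi(c+r)=2\sin(2\pi c)\sin(2\pi r)$. Therefore
\begin{equation}\label{bellrefl}
B(c-r)\geq B(c+r)\qquad\text{for }0\leq c\leq\tfrac12,\quad 0<r<\tfrac12,
\end{equation}
with strict inequality if $B$ is strict and $0<c<1/2$.

If $B$ is a strict bell, so is its convolution with $\theta_t$ on $\R/\Z$. Indeed, for $0<u<1/2$, \eqref{bellrefl} gives
\begin{equation}\label{bellconv}
(\theta_t*B)'(u)=\int_0^{1/2}B'(r)\big[\theta_t(u-r)-\theta_t(u+r)\big]dr<0 .
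\end{equation}

\subsection{Two reductions}

Let $\cC$ be the set of Lipschitz functions $\varphi\in C^2(\R)$ such that $\varphi''>0$. The first reduction is standard. It allows us to work in $\cC$.

\begin{lemma}\label{redconvex}
Let $F_1,F_2$ be integrable functions on two probability spaces, with the same mean and with values in an open interval $I$. Assume that $\int\varphi(F_1)<\int\varphi(F_2)$ for all $\varphi\in\cC$. Then $\int\varphi(F_1)\leq\int\varphi(F_2)$ for any convex $\varphi$ on $I$. The inequality is strict if $\varphi$ is strictly convex and $\int\varphi(F_1)$ is finite.
\end{lemma}

\begin{proof}
Let $\delta(\lambda)=\int(F_2-\lambda)_+-\int(F_1-\lambda)_+$. Since the means agree, we also have $\delta(\lambda)=\int(\lambda-F_2)_+-\int(\lambda-F_1)_+$. The function $\delta$ is continuous. It is nonnegative, because $h\mapsto(h-\lambda)_+$ is a uniform limit of elements of $\cC$. Fix $h_0\in I$. A convex function $\varphi$ on $I$ differs by an affine function from
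$$
h\mapsto\int_{I\cap\{\lambda\geq h_0\}}(h-\lambda)_+\,\varphi''(d\lambda)+\int_{I\cap\{\lambda<h_0\}}(\lambda-h)_+\,\varphi''(d\lambda).
$$
Hence $\int\varphi(F_2)=\int\varphi(F_1)+\int_I\delta(\lambda)\varphi''(d\lambda)$. Taking $\varphi\in\cC$ shows that $\delta>0$ on some open subinterval of $I$. If $\varphi$ is strictly convex, then $\varphi''$ gives positive mass to this subinterval.
\end{proof}

The second reduction shows that it is enough to study horizontal shears in the region
$$
\cD:=\{x+iy\;;\;0<x<1/2,\ y>0,\ 3y^2>4x\}.
$$
We will use the following elementary fact:
\begin{itemize}
\item[$(*)$] Let $g$ be continuous on an interval. Assume that for each point $\xi$ other than the left endpoint, $g(\xi-\varepsilon)>g(\xi)$ for all small $\varepsilon>0$. Then $g$ is strictly decreasing.
\end{itemize}
Indeed, the maximum of $g$ on a subinterval $[a,b]$ can only be attained at $a$.

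\begin{lemma}\label{redshear}
Let $\Phi$ be a real function of lattices of area $1$ which is invariant under isometries. Assume that $\Phi(\tau):=\Phi(L_\tau)$ is continuous, and strictly decreasing in $x$ on each horizontal segment of $\cD$. Then $\Lambda$ is the only minimizer of $\Phi$, up to rotation.
\end{lemma}

\begin{proof}
If $3y^2\geq2$, the whole segment $0<x<1/2$ lies in $\cD$. As $\Phi$ is continuous, and even and $1$-periodic in $x$, we get
\begin{equation}\label{toline}
\Phi(x+iy)\geq\Phi(1/2+iy)\qquad\text{for }x\in\R,\ 3y^2\geq2,
\end{equation}
with equality only if $x\in1/2+\Z$. It remains to see that $y\mapsto\Phi(1/2+iy)$ is strictly increasing on $[\sqrt3/2,+\infty)$.

Let $\tau=1/2+iy$ with $y>\sqrt3/2$, and let $\tau'=x'+iy'=1/\bar\tau$. We have $x'=1/(2|\tau|^2)<1/2$ and $y'^2/x'=2y^2/|\tau|^2>3/2$, so $\tau'\in\cD$. For small $\varepsilon>0$, the point $\tau_\varepsilon=1/\overline{(\tau'+\varepsilon)}$ has imaginary part
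$$
y_\varepsilon=\frac{y'}{(x'+\varepsilon)^2+y'^2},
$$
and these values fill a left neighbourhood of $y$. By the assumption and \eqref{toline},
$$
\Phi(\tau)=\Phi(\tau')>\Phi(\tau'+\varepsilon)=\Phi(\tau_\varepsilon)\geq\Phi(1/2+iy_\varepsilon).
$$
We conclude by applying $(*)$ to $y\mapsto-\Phi(1/2+iy)$.
\end{proof}

\section{Integral representation and first applications}

In this section we study the function $K$ of \eqref{defK} under the assumption
\begin{equation}\label{acute}
0<x<1/2,\qquad t\geq\sigma x(1-x).
\end{equation}
For the parameters \eqref{pK}, the second condition is $y^2\geq x(1-x)$. It means that the triangle $(0,1,\tau)$ is not obtuse, and it holds for all $s$ when $\tau\in\cD$. Notice that \eqref{acute} remains true when $\sigma$ decreases.

\subsection{The heat kernel on a row and between two rows}

\begin{lemma}\label{row}
Under \eqref{acute}, the function
$$
R_\sigma(u):=K_{t,\sigma}(u,0)=\sum_{k\in\Z}\gamma_\sigma(k)\theta_t(u-kx)
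$$
is a strict bell.
\end{lemma}

\begin{proof}
Let $t_0=\sigma x(1-x)$. Completing the square, we find
$$
\gamma_\sigma(k)\,\gamma_{t_0}(u-m-kx)=\gamma_{\sigma x}(u-m)\,\gamma_{\sigma(1-x)}(u-m-k).
$$
Summing over $m$ and $k$ gives $K_{t_0,\sigma}(u,0)=\theta_{\sigma x}(u)\,\theta_{\sigma(1-x)}(u)$. This product of two positive strict bells is a strict bell. If $t>t_0$, then $R_\sigma$ is its convolution with $\theta_{t-t_0}$, and we use \eqref{bellconv}.
\end{proof}

Next we recall the classical Poisson formula for the heat equation on an interval. For $0<v<\ell\leq1$ and $\rho>0$, let
\begin{equation}\label{defP}
P_\ell(v,\rho):=-\partial_v\sum_{n\in\Z}\gamma_\rho(v+2\ell n)
=\frac{\pi}{2\ell^2}\sin\Big(\frac{\pi v}\ell\Big)\,\Theta'_{\rho/4\ell^2}\Big(\cos\frac{\pi v}\ell\Big)>0 .
\end{equation}

\begin{lemma}\label{poisson}
Let $w(v,\sigma)=\sum_{k\in\Z}a_k\gamma_\sigma(v-k)$, where $(a_k)$ has polynomial growth. For $0<v<\ell\leq1$,
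$$
w(v,\sigma)=\int_0^\sigma\big[P_\ell(v,\sigma-\rho)\,w(0,\rho)+P_\ell(\ell-v,\sigma-\rho)\,w(\ell,\rho)\big]d\rho .
$$
\end{lemma}

\begin{proof}
Since $P_\ell>0$, it suffices to treat $w=\gamma_\sigma(v-k)$. Both sides are continuous in $\sigma$, so we compare their integrals against $e^{-\lambda^2\sigma/2}d\sigma$ for $\lambda>0$. This transform sends $\gamma_\sigma(v-k)$ to $g(v)=e^{-\lambda|v-k|}/\lambda$. Summing over $n$ in \eqref{defP}, we see that it sends $P_\ell(v,\cdot)$ to $\sinh(\lambda(\ell-v))/\sinh(\lambda\ell)$. The identity becomes
$$
g(v)=\frac{\sinh(\lambda(\ell-v))}{\sinh(\lambda\ell)}\,g(0)+\frac{\sinh(\lambda v)}{\sinh(\lambda\ell)}\,g(\ell).
$$
It holds because $g''=\lambda^2g$ on $(0,\ell)$, an interval which contains no integer.
\end{proof}

We write $P=P_1$. Since $K_{t,\rho}(u,1)=R_\rho(u-x)$, Lemma \ref{poisson} gives our \textbf{integral representation}: for $0<v<1$,
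\begin{equation}\label{rep}
K(u,v)=\int_0^\sigma\big[P(v,\sigma-\rho)\,R_\rho(u)+P(1-v,\sigma-\rho)\,R_\rho(u-x)\big]d\rho .
\end{equation}
Here $t$ is fixed, and every $R_\rho$ is a strict bell by Lemma \ref{row}. As $\rho\to0$, the function $R_\rho$ and its derivatives are $O(\rho^{-1/2})$. Moreover $P$ and $\partial_vP$ are bounded when $v$ stays in a compact subset of $(0,1)$. So \eqref{rep} can be differentiated in $u$ and in $v$.

We also need the derivative of $K$ across a row.

\begin{lemma}\label{normal}
Under \eqref{acute}, there is a strict bell $C$ such that
\begin{equation}\label{eqC}
2\sigma\,\partial_vK(u,0)=C(u-x)-C(u+x).
\end{equation}
Moreover $C$ is a sum of translates of $\theta_t$ with nonnegative weights of total mass $\sum_{k\in\Z}k^2\gamma_\sigma(k)$.
\end{lemma}

\begin{proof}
For $k\geq0$ let $D_k(u)=\sum_{j=0}^{k-1}\theta_t\big(u+(k-1-2j)x\big)$, and let $D_{-k}=-D_k$. For all $k\in\Z$,
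\begin{align*}
D_k(u-x)-D_k(u+x)&=\theta_t(u-kx)-\theta_t(u+kx),\\
D_{k+1}(u)-D_{k-1}(u)&=\theta_t(u-kx)+\theta_t(u+kx).
\end{align*}
We set $C=\sum_kk\gamma_\sigma(k)D_k$, which has the announced form. Since
$$
\sigma\partial_vK(u,0)=\sum_kk\gamma_\sigma(k)\theta_t(u-kx),
$$
the first identity gives \eqref{eqC}.

Now let $w(v,\rho)=\sum_kD_k\gamma_\rho(v-k)$, so that $C=\sigma\partial_vw(0,\sigma)$. We have $w(0,\rho)=0$. By the second identity,
$$
w(1,\rho)=\frac12\sum_k\gamma_\rho(k)(D_{k+1}-D_{k-1})=R_\rho .
$$
Lemma \ref{poisson} gives $w(v,\sigma)=\int_0^\sigma P(1-v,\sigma-\rho)R_\rho\,d\rho$. We divide by $v$ and let $v\to0$. By \eqref{defP} and dominated convergence,
$$
C=\frac{\pi^2\sigma}2\int_0^\sigma\Theta'_{(\sigma-\rho)/4}(-1)\,R_\rho\,d\rho ,
$$
and this is a strict bell.
\end{proof}

\subsection{Reflections}

For $0<x<1/2$, our set of reflection centres is $S_x:=\{x/2\}\cup[x,1/2]$.

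\begin{defi}
We denote by $\cF_x$ the set of continuous $1$-periodic functions $F$ such that
$$
F(c-r)\geq F(c+r)\qquad\text{for all }c\in S_x,\ 0<r<1/2,
$$
with strict inequality when $c\in[x,1/2)$. We denote by $\cJ_x$ the set of $1$-periodic $C^1$ functions $J$ such that
\begin{enumerate}
\item[(i)] $\displaystyle\int_0^1F(u)J'(u)\,du>0$ for every $F\in\cF_x$;
\item[(ii)] $J'<0$ on $[1/2,(1+x)/2]$.
\end{enumerate}
\end{defi}

Both sets are stable under addition of constants. They are also stable under integration with respect to a nonzero positive measure, when the integral converges absolutely in $C^0$ for $\cF_x$, and in $C^1$ for $\cJ_x$. Finally, if $F\in\cF_x$ and $g$ is continuous and strictly increasing, then $g\circ F\in\cF_x$. This last property is what allows us to handle all convex functions.

\begin{lemma}\label{cones}
\begin{enumerate}
\item The sum of a strict bell centred at $x$ and of finitely many bells centred at points of $S_x$ belongs to $\cJ_x$.
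\item Any $F\in\cF_x$ attains its minimum at some point of $[1/2,(1+x)/2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a bell $B$, a centre $c\in S_x$ and $F\in\cF_x$, we have
$$
\int_0^1F(u)B'(u-c)\,du=\int_0^{1/2}\big[F(c-r)-F(c+r)\big]\,\big(-B'(r)\big)\,dr\geq0 .
$$
For $u\in[1/2,(1+x)/2]$ we have $u-c\in[0,1/2]$, so $B'(u-c)\leq0$. Both inequalities are strict when $c=x$ and $B$ is strict. This proves the first point.

For the second point, a minimum point of $F$ cannot lie in $(c-1/2,c)$ for any $c\in[x,1/2)$. These intervals cover $(x-1/2,1/2)$, so there is a minimum point $u\in[1/2,1/2+x]$. If $u>(1+x)/2$, the reflection about $x/2$ gives $F(1+x-u)\leq F(u)$, and $1+x-u\in[1/2,(1+x)/2]$.
\end{proof}

\begin{prop}\label{key}
Assume \eqref{acute} and let $0<v\leq1/2$. Then
$$
K(\cdot,v)\in\cF_x\qquad\text{and}\qquad\partial_vK(\cdot,v)-\pi\cot(\pi v)\,K(\cdot,v)\in\cJ_x .
$$
\end{prop}

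\begin{proof}
By \eqref{defP} and \eqref{Thetapos}, $P(v,\rho)\geq P(1-v,\rho)>0$. So the integrand in \eqref{rep} has the form $aR(u)+bR(u-x)$, with $a\geq b>0$ and $R$ a strict bell. For $c\in[x,1/2]$ we apply \eqref{bellrefl} to each of the two terms, and the inequality for the first term is strict if $c<1/2$. For $c=x/2$, the function $b(R(u)+R(u-x))$ is symmetric about $c$, and we apply \eqref{bellrefl} to $(a-b)R$. Hence $K(\cdot,v)\in\cF_x$.

Next, for any $v\in(0,1)$, \eqref{defP} gives
$$
Q(v,\rho):=\pi\cot(\pi v)P(v,\rho)-\partial_vP(v,\rho)=\frac{\pi^2}2\sin^2(\pi v)\,\Theta''_{\rho/4}(\cos\pi v)>0 .
$$
Differentiating \eqref{rep} and using $\cot(\pi(1-v))=-\cot(\pi v)$, we obtain
$$
\partial_vK-\pi\cot(\pi v)K=\int_0^\sigma\big[Q(1-v,\sigma-\rho)\,R_\rho(u-x)-Q(v,\sigma-\rho)\,R_\rho(u)\big]d\rho .
$$
As $-R_\rho$ is a bell centred at $1/2$, the integrand belongs to $\cJ_x$ by Lemma \ref{cones}.
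\end{proof}

\subsection{The case of the heat kernel}

The next proposition is not needed for the proofs of the main theorems, but it shows the mechanism in the simplest case. Its last two assertions are the theorems of Montgomery \cite{Mont} and of B\'etermin, Faulhuber and Steinerberger \cite{BFS}.

\begin{prop}\label{heat}
Let $s>0$ and $\varphi\in\cC$. Up to rotation, $\Lambda$ is the only minimizer of $\int_{T_L}\varphi(p_L(\cdot,s))$, the only minimizer of $\max p_L(\cdot,s)$ and the only maximizer of $\min p_L(\cdot,s)$.
\end{prop}

\begin{proof}
By Lemma \ref{redshear}, it suffices to prove strict monotonicity in $x$ for $\tau\in\cD$. Let $0<v\leq1/2$ and $N=\partial_vK-\pi\cot(\pi v)K$. Since $\int_0^1\varphi'(K)\partial_uK\,du=0$, formula \eqref{dxK} and Proposition \ref{key} give
$$
\frac d{dx}\int_0^1\varphi(K)\,du=-\sigma\int_0^1\varphi'(K)\,\partial_uN\,du<0 .
$$
We conclude with \eqref{half}.

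The maximum of $K$ is $K(0,0)$, because the Fourier coefficients of $p_L$ are positive. By \eqref{dxK} and \eqref{eqC}, $\partial_xK(0,0)=C'(x)<0$.

Finally, take a minimum point $(u,v)$ of $K$ with $0\leq v\leq1/2$. If $v>0$, we may choose $u\in[1/2,(1+x)/2]$ by Lemma \ref{cones}. There $\partial_uK=0$ and $\partial_xK=-\sigma\partial_uN>0$. If $v=0$, then $u=1/2$ by Lemma \ref{row}, and $\partial_xK=-C'(1/2-x)>0$. In both cases a small decrease of $x$ strictly decreases the minimum, and we apply $(*)$ to $-\min K$.
\end{proof}

\section{Lattice states in the lowest Landau level}

\subsection{Convex means: Proof of Theorem \ref{THM1}.A}

In our coordinates, $H=H_{L_\tau}$ is given by Jacobi's odd theta function:
\begin{equation}\label{Hseries}
H(u,v)=\sqrt{2y}\,\Big|\sum_{n\in\Z+1/2}e^{i\pi xn^2}\,e^{-\pi y(n+v)^2}\,e^{2i\pi n(u+1/2)}\Big|^2 .
\end{equation}
Indeed, the sum equals $e^{-\pi yv^2}$ times an entire function of $u+iyv$ whose zeros are simple and form the lattice $\Z+\tau\Z$. So the right-hand side satisfies \eqref{defH}. It is $L_\tau$-periodic, and it has mean $1$ by Parseval's formula.

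Expand the square in \eqref{Hseries} as a double sum over $(n,m)$. On each term, the operators $\partial_x$, $\partial_u$ and $\partial_v$ act as multiplication by $i\pi(n-m)(n+m)$, $2i\pi(n-m)$ and $-2\pi y(n+m+2v)$. Hence $\partial_xH=-v\partial_uH-(4\pi y)^{-1}\partial_u\partial_vH$. Let $G=G_{L_\tau}$. By \eqref{HG}, outside the lattice this reads
\begin{equation}\label{dxH}
\partial_xH=-v\,\partial_uH+\frac1y\,\partial_u\big(H\,\partial_vG\big).
\end{equation}

Let $\tau\in\cD$ and $0<v\leq1/2$. We have $G=\frac12\int_0^{+\infty}(K_{sy,s/y}-1)\,ds$. Integrating Proposition \ref{key} in $s$, we get
\begin{equation}\label{GM}
G(\cdot,v)\in\cF_x,\qquad M:=\partial_vG(\cdot,v)-\pi\cot(\pi v)\,G(\cdot,v)\in\cJ_x .
\end{equation}

\begin{proof}[Proof of Theorem \ref{THM1}.A]
Let $\varphi\in\cC$ and $\psi(h)=h\varphi'(h)-\varphi(h)$, so that $\psi'(h)=h\varphi''(h)>0$ for $h>0$. By \eqref{dxH} and two integrations by parts,
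$$
\frac d{dx}\int_0^1\varphi(H)\,du=-\frac1y\int_0^1\varphi''(H)\,H\,\partial_uH\,\partial_vG\,du=\frac1y\int_0^1\psi(H)\,\partial_u\partial_vG\,du .
$$
By \eqref{HG}, $-\psi(H)$ is a strictly increasing function of $G$. Thus $\int_0^1\psi(H)\partial_uG\,du=0$, and $-\psi(H(\cdot,v))\in\cF_x$. It follows from \eqref{GM} that
$$
\frac d{dx}\int_0^1\varphi(H)\,du=\frac1y\int_0^1\psi(H)\,M'\,du<0 .
$$
By \eqref{half}, the continuous function $\Phi(L)=\int_{T_L}\varphi(H_L)$ is strictly decreasing on the horizontal segments of $\cD$. Lemma \ref{redshear} gives $\Phi(\Lambda)<\Phi(L)$, and Lemma \ref{redconvex} extends the result to all convex functions.
\end{proof}

\subsection{Supremum: Proof of Theorem \ref{THM1}.B}

\begin{proof}
Let $\tau\in\cD$. Take a maximum point $(u,v)$ of $H$, that is to say a minimum point of $G$, with $0\leq v\leq1/2$. At such a point $\partial_uH=\partial_uG=0$, so \eqref{dxH} gives
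$$
\partial_xH=\frac Hy\,\partial_u\partial_vG .
$$
If $v>0$, we may choose $u\in[1/2,(1+x)/2]$ by \eqref{GM} and Lemma \ref{cones}. Then $\partial_u\partial_vG=M'(u)<0$.

If $v=0$, then $u=1/2$, because $G(\cdot,0)$ is even and strictly decreasing on $(0,1/2]$ by Lemma \ref{row}. For each $s$, \eqref{eqC} gives $\sigma\partial_u\partial_vK(1/2,0)=C'(1/2-x)<0$. Integrating in $s$, we find again $\partial_u\partial_vG<0$.

Thus $\partial_xH<0$ at some maximum point, and a small decrease of $x$ strictly increases $\max H$. We conclude by $(*)$ and Lemma \ref{redshear}.
\end{proof}

\begin{examples}
Among Bravais lattices of area $1$, and up to rotation, $\Lambda$ is:
\begin{itemize}
\item the only minimizer of $\|H_L\|_{L^r}$ for each $r\in(1,+\infty]$, the case $r=2$ being the classical one of Abrikosov's ratio;
\item the only maximizer of $\int_{T_L}H_L^r$ for each $r\in(0,1)$, and of the entropy $-\int_{T_L}H_L\log H_L$;
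\item for each $\beta\in[1,2]$, the only minimizer of
$$
\inf_{a>0}\int_{T_L}\big(aH_L^{\beta/2}-1\big)^2=1-\frac{\big(\int_{T_L}H_L^{\beta/2}\big)^2}{\int_{T_L}H_L^\beta}.
$$
For these exponents, this solves the restriction to lattices of Hedenmalm's planar zero packing problem \cite{Hed}.
\end{itemize}
\end{examples}

\section{Completely monotonic potentials}

Theorem \ref{THM2} does not follow from Proposition \ref{heat} by superposition, since a convex mean is not linear in the field. Moreover the coefficient $\sigma$ in \eqref{dxK} depends on $s$, so the term $\pi\cot(\pi v)K$ of Proposition \ref{key} no longer produces an exact derivative after integration in $s$. We use instead
\begin{equation}\label{defJ}
J_{t,\sigma}(u,v):=\sum_{k\in\Z}\Big(k-\frac12\Big)\gamma_\sigma(v-k)\,\theta_t(u-kx)=\sigma\partial_vK+\Big(v-\frac12\Big)K .
\end{equation}
With this function, \eqref{dxK} has constant coefficients:
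\begin{equation}\label{dxKJ}
\partial_xK=-\partial_uJ_{t,\sigma}-\frac12\,\partial_uK .
\end{equation}

\subsection{An estimate on the row}

This is the only place in the paper where numerical inequalities are used.

\begin{lemma}\label{Jrow}
If $0<x<1/2$ and $3t\geq4\sigma x$, then $J_{t,\sigma}(\cdot,0)\in\cJ_x$.
\end{lemma}

\begin{proof}
The assumption implies \eqref{acute}. Let $R=R_\sigma$ and $C$ be the strict bells of Lemmas \ref{row} and \ref{normal}. By \eqref{defJ} and \eqref{eqC},
\begin{equation}\label{J0}
2J_{t,\sigma}(u,0)=C(u-x)-C(u+x)-R(u)=2C(u-x)-E(u),
\end{equation}
where $E(u):=R(u)+C(u-x)+C(u+x)$ is even. We show that Lemma \ref{cones} applies in each of three cases.

\medskip\noindent\textbf{CASE 1: $x\leq1/4$.}
The functions $-C(u+x)$ and $-R(u)$ are bells centred at $1/2-x$ and at $1/2$. Both points belong to $[x,1/2]$, so the first expression in \eqref{J0} has the required form.

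\medskip
In the two other cases $x>1/4$, and therefore $\sigma\leq3t$.

\medskip\noindent\textbf{CASE 2: $x>1/4$ and $t\leq1/20$.}
It suffices to show that $E$ is a bell, since $-E$ is then a bell centred at $1/2$. We write $E=\gamma_\sigma(0)(\theta_t+\widetilde E)$. The function $\widetilde E$ is even, and it is a sum of translates of $\theta_t$ with nonnegative weights of total mass
$$
\sum_{k\geq1}(2+4k^2)e^{-k^2/2\sigma}\leq7e^{-1/6t}.
$$
Here we used $e^{-1/2\sigma}\leq e^{-1/6t}<0.04$.

Let $A=\gamma_t(0)/t$. We have $\gamma_t''(u)>0$ for $|u|\geq1/2$, and the Fourier coefficients of $\theta_t$ are positive. Hence
$$
\max|\theta_t''|=-\theta_t''(0)\leq A,\qquad
\theta_t''(1/2)\geq2\gamma_t''(1/2)=2\Big(\frac1{4t}-1\Big)Ae^{-1/8t}\geq8Ae^{-1/8t}.
$$
Let $0<u<1/2$ and $d=\min(u,1/2-u)$. Since $\widetilde E'$ vanishes at $0$ and at $1/2$, we get $|\widetilde E'(u)|\leq7Ad\,e^{-1/6t}$. On the other hand, \eqref{triple} gives $\theta_t''(1/2)=4\pi^2\Theta_t'(-1)$. With \eqref{Thetapos} and $\sin2\pi u\geq4d$, we obtain
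$$
-\theta_t'(u)=2\pi\sin(2\pi u)\,\Theta_t'(\cos2\pi u)\geq\frac{2d}\pi\,\theta_t''(1/2)\geq\frac{16}\pi Ad\,e^{-1/8t}.
$$
Finally $\frac{16}\pi e^{1/24t}\geq\frac{16}\pi e^{5/6}>7$, so $E'(u)<0$.

\medskip\noindent\textbf{CASE 3: $x>1/4$ and $t\geq1/20$.}
For a smooth even function $B(u)=\sum_{m\geq0}B_m\cos2\pi mu$, we set $\dot B(u)=-B'(u)/(2\pi\sin2\pi u)$ on $(0,1/2)$. Thus $B$ is a bell if and only if $\dot B\geq0$. Since $|\sin m\alpha|\leq m|\sin\alpha|$,
\begin{equation}\label{dot}
|\dot B-B_1|\leq\sum_{m\geq2}m^2|B_m| .
\end{equation}
Let $q=e^{-2\pi^2t}$ and $Z=\theta_\sigma(0)$. The inequality $\theta_\sigma''(0)\leq0$ means that $\sum_kk^2\gamma_\sigma(k)\leq\sigma Z$. Therefore, for $m\geq1$, the Fourier coefficients of $R$ and $C$ satisfy
$$
|R_m|\leq2q^{m^2}Z,\qquad|C_m|\leq2q^{m^2}\sigma Z .
$$
By Poisson summation,
$$
R_1=2q\sum_{k\in\Z}\gamma_\sigma(k)\cos2\pi kx
=2q\,e^{-2\pi^2\sigma x^2}\sum_{n\in\Z}e^{-2\pi^2\sigma n^2}\cosh(4\pi^2\sigma nx)\geq2q\,e^{-\pi^2\sigma/2}Z .
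$$
Using $\sigma\leq3t$, we deduce that
\begin{equation}\label{num}
\frac1{R_1}\sum_{m\geq2}m^2\big(|R_m|+4|C_m|\big)\leq(1+12t)\sum_{m\geq2}m^2e^{-\pi^2t(2m^2-7/2)}<1 .
\end{equation}
Indeed, each term of the middle expression decreases with $t$, because $12<9\pi^2/2$. At $t=1/20$, the term $m=2$ of the series is less than $0.44$ and the others add up to less than $0.01$, which gives the bound $1.6\times0.45=0.72$.

Let $\eta=\sum_{m\geq2}m^2|C_m|$. We have $E_m=R_m+2C_m\cos2\pi mx$, and $C_1>0$ because $C$ is a strict bell. By \eqref{dot} and \eqref{num},
$$
\dot C\geq C_1-\eta,\qquad
\inf\dot E\geq R_1-2C_1-\sum_{m\geq2}m^2|R_m|-2\eta>-2(C_1-\eta).
$$
Let $b=\max(0,-\inf\dot E)$. Then $E(u)+b\cos2\pi u$ is a bell. Moreover $2C(u)-b\cos2\pi u$ is a strict bell: this is clear if $b=0$, and otherwise $b<2(C_1-\eta)\leq2\dot C$. Now \eqref{J0} can be written as
\begin{align*}
2J_{t,\sigma}(u,0)={}&\big[2C(u-x)-b\cos2\pi(u-x)\big]-\big[E(u)+b\cos2\pi u\big]\\
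&+2b\cos(\pi x)\cos2\pi(u-x/2).
\end{align*}
The three terms are a strict bell centred at $x$, a bell centred at $1/2$ and a bell centred at $x/2$.
\end{proof}

\subsection{Convex means: Proof of Theorem \ref{THM2}}

\begin{prop}\label{Jall}
If $0<x<1/2$, $3t\geq4\sigma x$ and $0<v<1/2$, then $J_{t,\sigma}(\cdot,v)\in\cJ_x$.
\end{prop}

\begin{proof}
We apply Lemma \ref{poisson} to \eqref{defJ}, with $\ell=1/2$:
$$
J_{t,\sigma}(u,v)=\int_0^\sigma\Big[P_{1/2}(v,\sigma-\rho)\,J_{t,\rho}(u,0)+P_{1/2}\big(\tfrac12-v,\sigma-\rho\big)\,J_{t,\rho}\big(u,\tfrac12\big)\Big]d\rho .
$$
As for \eqref{rep}, the integral converges absolutely in $C^1$. Let $0<\rho\leq\sigma$. We have $J_{t,\rho}(\cdot,0)\in\cJ_x$ by Lemma \ref{Jrow}. We also have $J_{t,\rho}(\cdot,1/2)=\rho\,\partial_vK_{t,\rho}(\cdot,1/2)\in\cJ_x$ by Proposition \ref{key}, since $\cot(\pi/2)=0$. The result follows because $P_{1/2}>0$.
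\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
Let $\varphi\in\cC$, $\tau\in\cD$, $0<v<1/2$ and $U=U^\mu_{L_\tau}(\cdot,v)$. For all $s>0$, the parameters $t=sy$ and $\sigma=s/y$ satisfy $3t>4\sigma x$. By Proposition \ref{key} we have $U\in\cF_x$, hence $\varphi'(U)\in\cF_x$. Integrating \eqref{dxKJ} with respect to $\mu$, we get
$$
\partial_xU=-\int_0^{+\infty}\partial_uJ_{sy,s/y}(\cdot,v)\,d\mu(s)-\frac12\,\partial_uU .
$$
Since $\int_0^1\varphi'(U)\partial_uU\,du=0$, Proposition \ref{Jall} yields
$$
\frac d{dx}\int_0^1\varphi(U)\,du=-\int_0^{+\infty}\Big(\int_0^1\varphi'(U)\,\partial_uJ_{sy,s/y}(u,v)\,du\Big)d\mu(s)<0 .
$$
The function $\Phi(L)=\int_{T_L}\varphi(U_L^\mu)$ is finite and continuous by Section \ref{secadm}, because $\varphi$ is Lipschitz. By \eqref{half}, it is strictly decreasing on the horizontal segments of $\cD$. Lemmas \ref{redshear} and \ref{redconvex} complete the proof.
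\end{proof}

\begin{examples}
\begin{itemize}
\item For $s>0$ and $0<a<1$, the largest amount of heat carried by a subset of $T_L$ of area $a$ is
$$
\min_{\lambda\in\R}\Big(\lambda a+\int_{T_L}(p_L(\cdot,s)-\lambda)_+\Big).
$$
It is therefore smallest for $L=\Lambda$. The same holds for the total variation distance $\frac12\int_{T_L}|p_L(\cdot,s)-1|$, so Brownian motion mixes fastest on the triangular torus at all times.
\item For the Green function, $\Lambda$ is the only minimizer, up to rotation, of $\int_{T_L}|G_L|^r$ for each $r>1$, and of $\int_{T_L}e^{\beta G_L}$ for each nonzero $\beta<4\pi$.
\item For any admissible $\mu$ and any $\beta>0$, the partition function $\int_{T_L}e^{-\beta U_L^\mu}$ of a test particle repelled by the crystal is smallest exactly for triangular lattices.
\end{itemize}
\end{examples}

\begin{remark}
Suppose that $f$ is completely monotonic and integrable at infinity but not at $0$, as is $f(r)=r^{-\alpha/2}$ for $\alpha>2$. Then $V_L(z)=\sum_{w\in L}f(\|z-w\|^2)$ is the increasing limit, as $\varepsilon\to0$, of the functions $\int_\varepsilon^{+\infty}p_L(z,s)d\mu(s)$, and Theorem \ref{THM2} applies to each of them. By dominated convergence, $\int_{T_\Lambda}\varphi(V_\Lambda)\leq\int_{T_L}\varphi(V_L)$ for every bounded nonincreasing convex function $\varphi$ on $[0,+\infty)$.
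\end{remark}

\end{document}
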